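\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Branching scaling limits in a planar Laplacian random growth model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In aggregate Loewner evolution, slits of capacity $c$ are attached to a cluster with density proportional to $|\Phi_n'(e^{\sigma+i\theta})|^{-\eta}$. We show that for $1<\eta<2$ and $\sigma$ of order $c^{(\eta+1)/(2(\eta-1))}$ the small-particle limits are random trees. Their tips compete according to the Laplacian path model and split at the times of a Poisson process, each split being caused by one misplaced particle. In a range that includes $1<\eta\le3/2$ we prove convergence to a unique limit law, under which every fork is symmetric with opening angle $2\pi/5$. The main new tool is a comparison principle for two competing tips.
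\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Conformal aggregation processes}

Diffusion-limited aggregation \cite{WS} and dielectric breakdown \cite{NPW} produce branched clusters. The usual explanation is that tips split at random and then screen one another through the surrounding harmonic field. Our aim is to derive this picture, as a scaling limit, from a model in which particles arrive one at a time and no branching rule is prescribed.

We use the framework of Hastings and Levitov \cite{HL}. Let $\Delta=\{|z|>1\}$. For $c>0$ and $\theta\in\RR$, let $f_c^\theta$ be the conformal map of $\Delta$ onto $\Delta$ minus a radial slit at $e^{i\theta}$, with $f_c^\theta(z)\sim e^cz$ at infinity. A sequence of angles determines maps and clusters
\[
\Phi_n=f_c^{\theta_1}\circ\dots\circ f_c^{\theta_n},\qquad K_n=\mathbb C\setminus\Phi_n(\Delta).
\]
In the small-particle limit, $c\to0$ and $n=\lfloor t/c\rfloor$.

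\subsection{Aggregate Loewner evolution}

Sola, Turner and Viklund \cite{STV} introduced the model $\mathrm{ALE}(0,\eta)$. Given the past, $\theta_{n+1}$ has density proportional to
\[
|\Phi_n'(e^{\sigma+i\theta})|^{-\eta},
\]
where $\sigma>0$ is a regularization parameter.

Three kinds of limit have been found for growth from a disk. For $\eta\le1$ and $\sigma$ not too small, the limit is a disk \cite{NT,NST1,NST2}. For $\eta<-2$ and very small $\sigma$ it is an $\mathrm{SLE}_4$ curve \cite{Hi1}. For $\eta>1$ and $\sigma\le c^\gamma$ it is a straight slit \cite{STV}; when $\eta<3$, this is proved for $\gamma>(\eta^2+2\eta-1)/(2(\eta-1)^2)$. The proof in \cite{STV} shows that every particle lands on its predecessor. Its authors point out that one exception might divide the growth between two branches.

Competition between existing branches is described by the Laplacian path model of Carleson and Makarov \cite{CM}. Higgs \cite{Hi2} proved that ALE started from finitely many macroscopic slits converges to this deterministic model when $\sigma$ is so small that no new branch forms. For two branches at the end of a half-line, Carleson and Makarov showed that both survive when $\eta<2$ in our parametrization. The angle $2\pi/5$ of the symmetric fork appears in \cite{CM,Ha}, and its stability is discussed in \cite{D17}. It agrees with measurements on stream networks \cite{D12}. Healey and Menon \cite{HM} construct Loewner chains that generate trees, with a genealogy given in advance and without Laplacian competition.

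We know of no earlier small-particle limit of a Laplacian aggregation model in which macroscopic branches are created and then compete. We obtain one here.

\section{Overview of results}

We first describe the limit. Let $(\Psi_t)_{t\le T}$ solve Loewner's equation
\[
\partial_t\Psi_t(z)=z\Psi_t'(z)\sum_jp_j(t)\frac{z+e^{ix_j(t)}}{z-e^{ix_j(t)}},\qquad\Psi_0(z)=z,
\]
where $p_j\ge0$ and $\sum_jp_j=1$. We call the $x_j$ \emph{tips}. The \emph{weight} of a tip is
\[
w_j=|\Psi_t''(e^{ix_j})|^{-1}:=\lim_{y\downarrow0}\,y\,|\Psi_t'(e^{y+ix_j})|^{-1}.
\]
The equations of the Laplacian path model are
\begin{align}
\dot x_j&=\sum_{i\ne j}p_i\cot\frac{x_j-x_i}2,\label{geo}\\
p_j&=\pi_j:=w_j^\eta\Big/\sum_iw_i^\eta .\label{law}
\end{align}
Thus each branch follows the hyperbolic geodesic to infinity, at a speed proportional to $w_j^{\eta-1}$.

A \emph{path tree} is such a chain with the following properties. It starts with one tip. At each of finitely many \emph{branching times}, one tip is replaced by two copies. The tips move continuously and are distinct, apart from the two copies at the instant of branching. The $p_j$ are bounded away from zero, and \eqref{geo}--\eqref{law} hold between branching times.

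Throughout, $1<\eta<2$, $T<\infty$, and $c\to0$ with
\begin{equation}\label{scaling}
\sigma^{\eta-1}c^{-(\eta+1)/2}\longrightarrow\lambda\in(0,\infty).
\end{equation}
Convergence of $(\Phi_{\lfloor t/c\rfloor},K_{\lfloor t/c\rfloor})$ is understood uniformly in $t\le T$, locally uniformly for the maps and in the Hausdorff metric for the clusters.

\begin{theorem}[Branching]\label{main1}
Let $1<\eta<2$ and assume \eqref{scaling}. Every sequence $c\to0$ has a subsequence along which $\mathrm{ALE}(0,\eta)$ converges in law. Every limit is almost surely a path tree, and its cluster is the disk together with a tree of simple arcs. The branching times form a Poisson process of rate $\lambda\Lambda(\eta)$, where $\Lambda(\eta)\in(0,\infty)$ is given by \eqref{rate} below.
\end{theorem}

\begin{theorem}[The scaling limit]\label{main2}
There is a constant $\eta_*>3/2$ such that the following hold for $1<\eta<\eta_*$.
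\begin{enumerate}
\item[(i)] A path tree is determined by its initial angle, its branching times and the tips that branch. At each fork, the two new arcs leave at angles $\pm\pi/5$ to the direction of their parent.
\item[(ii)] Under \eqref{scaling}, $\mathrm{ALE}(0,\eta)$ converges in law to the path tree with uniform initial angle in which tip $j$ branches at rate $\lambda\Lambda(\eta)\,p_j(t)$.
\end{enumerate}
\end{theorem}

The existence of the process in (ii) is part of the statement. The value $\eta=3/2$ is covered. There, the speed of a tip is proportional to the coefficient of the square-root singularity of the Green's function, which is the path model's analogue of the DLA rule.

The constant $\eta_*$ is defined in Lemma \ref{gain} and is less than $1.55$. For $\eta_*\le\eta<2$ we do not prove that the limit is unique, and we expect asymmetric forks. We prove nothing for $\eta\ge2$, or for $\sigma$ larger than in \eqref{scaling}.

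\subsection{A related urn model}\label{urnsec}

Near a tip, the cluster map looks like $\psi(z)=z^2/2$ on the upper half-plane $\HH$. A particle at $x\in\RR$ replaces $\psi(z)$ by $\psi\big(x+\sqrt{(z-x)^2-4}\big)$. Attach one particle at $u\ne0$, so that $\psi'$ has two real zeros $x_1,x_2$. From then on, attach each particle exactly at one of the two current zeros, chosen with probability proportional to $|\psi''(x_j)|^{-\eta}$. We call this process the \emph{urn}. Let $\chi(u)$ be the probability that both tips are chosen infinitely often, and set
\begin{equation}\label{rate}
\Lambda(\eta)=\frac1J\int_\RR\chi(u)|u|^{-\eta}\,du,\qquad J=\int_\RR(1+x^2)^{-\eta/2}\,dx .
\end{equation}

\subsection{Overview of the proof and organization of the paper}

Under \eqref{scaling}, a bounded number of the $T/c$ particles miss a tip by a distance comparable to their own size. Each of them starts a copy of the urn. If both tips of the urn survive, the split is amplified through all scales. To identify the limit we must show that it forgets its microscopic origin along the way, however asymmetric that origin was.

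Section \ref{flows} sets up the Loewner flow and states two estimates near a tip. Section \ref{two} proves the comparison principle. From it we deduce that the symmetric fork is the only one possible, that the urn has the required dichotomy, and that path trees are unique. Section \ref{conv} compares ALE with an auxiliary process and proves the theorems. Section \ref{est} contains the deferred estimates. The use of the reverse flow, and of an auxiliary process that grows at the tips, follows \cite{STV,Hi2}.

\subsubsection*{Notation}
We write $\delta=\sqrt c$, so that $(\sigma/\delta)^{\eta-1}\sim\lambda c$ and $\sigma=o(c^{3/2})$. Distances between angles are taken modulo $2\pi$. The letter $A$ denotes constants depending only on $\eta,\lambda,T$. The letter $B$ denotes constants that may depend on further fixed parameters, but not on $c$.

\section{Loewner flows}\label{flows}

\subsection{Logarithmic coordinates}

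Define the univalent map $U_t:\HH\to\HH$ by $U_t(x+iy)=X+iY$, where $\Psi_t(e^{y+ix})=e^{Y+iX}$. Then $U_t=U_r\circ U_{r,t}$ for $r\le t$, where
\begin{equation}\label{flow}
\partial_rU_{r,t}=\sum_jp_j(r)\,k\big(U_{r,t}-x_j(r)\big),\qquad U_{t,t}(z)=z,\qquad k(z)=\cot(z/2).
\end{equation}
We speak of the forward or backward flow according as $r$ increases or decreases. ALE is driven by a unit mass at $\theta_n$ during $((n-1)c,nc]$. One particle at $0$ corresponds to the map $f$ given by
\begin{equation}\label{slit}
\cos(f(z)/2)=e^{c/2}\cos(z/2),\qquad f'(z)=e^{c/2}\,\frac{\sin(z/2)}{\sin(f(z)/2)} .
\end{equation}

Set
\[
W_t(z)=\frac{e^{-\Im U_t(z)}}{|U_t'(z)|},\qquad S_t(z)=W_t(z)\Im z .
\]
Then $W_t=W_r(U_{r,t})/|U_{r,t}'|$ and $w_j=S_t(x_j+i0)$. The ALE density is proportional to $W_{nc}(x+i\sigma)^\eta$. We call the integral of this function over a set of angles the \emph{mass} of the set.

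By Koebe's distortion theorem, $y/|U_t'(x+iy)|$ is nondecreasing in $y$. By \eqref{flow}, $|\log|U_t'||\le2t/y^2$. Hence, for $t\le T$ and bounded heights,
\begin{equation}\label{koebe}
S_t(x+iy')\le AS_t(x+iy)\quad(y'\le y),\qquad S_t(x+iy)\le A(y+\sqrt t).
\end{equation}
At bounded heights, $\log S_t$ is also $A$-Lipschitz in the hyperbolic metric. Finally, $W_t^\eta$ is subharmonic and periodic, and is bounded on $\{y\ge\sigma\}$. Its integral over a period is therefore nonincreasing in $y$.

\subsection{The flow near a tip}

Consider a time window $[t_0,t]$ and a tip $x_j$ that obeys \eqref{geo}. We do not assume \eqref{law}. Let $\tau=\int_{t_0}^tp_j$. In the \emph{discrete} case, one tip grows during each step of length $c$, and we allow $x_j$ to jump at the start of each of its own steps. The jump at its $l$th most recent step is written $\delta u_l$, and $u_l$ is called an \emph{offset}. Otherwise there are no jumps.

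Let $g$ be the smaller of $1$ and the least distance from $x_j$ to another tip during the window. Put
\[
\vt=\frac\tau{g^2}+\int_{t_0}^t\sum_{i\ne j}\frac{p_i\,dr}{|x_i-x_j|^2},\qquad\omega=\sum_l\frac{|u_l|}{\sqrt l}.
\]
The window is \emph{admissible} if $\vt\le\vt_0$ and $\sum|u_l|\le\vt_0$, where $\vt_0$ is a small absolute constant. Run the backward flow from $x_j(t)+z$, and let $Z$ be its position relative to $x_j$. Let $Z_l$ be the value of $Z$ just before the $l$th jump is undone, and set
\[
\Pi(z)=\prod_l\frac{|Z_l|}{|Z_l+\delta u_l|}.
\]
The next two lemmas are proved in Section \ref{est}.

\begin{lemma}\label{tip}
In an admissible window the following hold.
\begin{enumerate}
\item[(a)] $w_j(t)=S_{t_0}\big(x_j(t_0)+2i\sqrt\tau\big)\,e^{O(\vt+\omega)}$. If $\tau=0$, the first factor is read as $w_j(t_0)$.
\item[(b)] If $|z|^2\le\tau$, the final value of $Z$ is at hyperbolic distance $O(\vt+\omega+|z|^2/\tau)$ from $2i\sqrt\tau$, and
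\[
W_t(x_j+z)=\frac{w_j(t)}{|z|}\,\Pi(z)\,e^{O(\vt+\omega+|z|^2/\tau)}.
\]
As $\vt+\omega\to0$ and $c\to0$, we have $\Pi(z)\to1$ uniformly in each sector $\Im z\ge\alpha|z|$, and also at $z=\delta u+i\sigma$ for almost every fixed $u$.
\item[(c)] In the discrete case with $\tau\ge c$, we have $W_t(x_j+z)=w_j(t)|z|^{-1}e^{O(|z|/\delta)}$ for $|z|\le\delta/4$. With other constants, this persists through a bounded number of further particles at distance at least $\eps\delta$ from the tip, for any fixed $\eps>0$.
\end{enumerate}
\end{lemma}

A particle with nonzero offset leaves the previous tip exposed, which makes $\Pi$ large near one point. The mass near these points is controlled as follows.

\begin{lemma}\label{stub}
In an admissible discrete window with $\tau\ge2L^2c$, where $L\ge1$, and for $0<y\le\delta$,
\[
\int_{|x|\le L\delta}\big(|z|^{-\eta}\,\Pi^\eta\,\mathbf 1_{\{\Pi>4\}}\big)\big|_{z=x+iy}\,dx\le Ay^{1-\eta}\sum_l|u_l|^\eta l^{-\eta}.
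\]
\end{lemma}

\section{Analysis of two competing tips}\label{two}

\subsection{A comparison principle}

A measurable control $q:(0,\infty)\to[-1,1]$ defines a \emph{fork}, as follows. Put
\[
p_1=\frac{1-q}2,\quad p_2=\frac{1+q}2,\quad x_1=m-\sqrt t,\quad x_2=m+\sqrt t,\quad m(t)=-\int_0^t\frac{q(r)}{2\sqrt r}\,dr .
\]
These tips satisfy \eqref{geo} with $k(z)$ replaced by $2/z$. Define $U_{0,t}$ by \eqref{flow} with the same replacement, and set
\[
\psi_t=\tfrac12U_{0,t}^2,\qquad S_t^q(z)=\Im z/|\psi_t'(z)|,\qquad w_j=S_t^q(x_j+i0).
\]
Lemma \ref{tip} holds for forks, with the same proof and without truncating $g$ at $1$.

By scaling we may look at time $1$. In the variables $\zeta=(U_{r,1}-m(r))/\sqrt r$ and $s=-\log r$, the backward flow is
\begin{equation}\label{V}
\frac{d\zeta}{ds}=V_q(\zeta)=\frac{P_q(\zeta)}{2(\zeta^2-1)},\qquad P_q(\zeta)=\zeta^3-5\zeta-q(\zeta^2+3).
\end{equation}
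For a constant control $Q$, the fork is self-similar. The map $\phi_Q(\zeta)=\psi_1(m(1)+\zeta)$ then satisfies
\begin{equation}\label{phi}
\phi_Q'V_Q=\phi_Q,\qquad\phi_Q(\zeta)\sim\zeta^2/2\quad\text{at infinity}.
\end{equation}

\begin{proposition}\label{compare}
If $Q_1\le q\le Q_2$ for constants $Q_1,Q_2\in[-1,1]$, then for all $y\ge0$,
\[
S_t^{Q_1}(x_2+iy)\le S_t^q(x_2+iy)\le S_t^{Q_2}(x_2+iy),
\]
where each fork is evaluated above its own tip $x_2$. In particular, for every control and $j=1,2$,
\begin{equation}\label{apriori}
y\big/\sqrt{y^2+4t}\le S_t^q(x_j+iy)\le1 .
\end{equation}
\end{proposition}

\begin{proof}
Take $t=1$ and let $\zeta_s$ solve \eqref{V} for the control $q$. Fix a constant $Q$ and consider
\[
H_s=e^{-s}\phi_Q'(\zeta_s)\,\partial\zeta_s/\partial\zeta_0 .
\]
Then $H_0=\phi_Q'(\zeta_0)$. Since $e^{-s/2}\zeta_s\to U_{0,1}(m(1)+\zeta_0)$, we have $H_\infty=\psi_1'(m(1)+\zeta_0)$.

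Write $N=\phi_Q''/\phi_Q'$ and $D=(\zeta^2+3)/(\zeta^2-1)$. We have $V_q=V_Q-\frac12(q-Q)D$, and \eqref{phi} gives $NV_Q+V_Q'=1$. Therefore
\[
\frac d{ds}\log H_s=-\tfrac12(q-Q)(ND+D')(\zeta_s).
\]
Now $N=2\zeta/(\zeta^2-1)-(\zeta^2-2Q\zeta-3)/P_Q$, so
\[
ND+D'=\frac{2\zeta P_Q-(\zeta^2+3)(\zeta^2-2Q\zeta-3)}{(\zeta^2-1)P_Q}=\frac{\zeta^2-9}{P_Q}.
\]
Evaluating each fork at the point with coordinate $\zeta_0$, we obtain
\begin{equation}\label{duhamel}
\log S_1^q-\log S_1^Q=\frac12\int_0^\infty\big(q(e^{-s})-Q\big)\Re\frac{\zeta_s^2-9}{P_Q(\zeta_s)}\,ds .
\end{equation}

It remains to show that the real part is nonnegative when $\zeta_0=1+iy$. This point lies in
\[
\mathcal R=\{x+iy:\ x\ge1,\ y>0,\ y^2\ge(x+1)^2-4\}.
\]
We claim that $\mathcal R$ is invariant. The field $V_q$ is a convex combination of
\[
V_{\pm1}=\frac{\zeta\mp1}2-\frac2{\zeta\mp1},
\]
and both of these increase $y$. On $x=1$ we have $\Re V_1=0$ and $\Re V_{-1}>0$. On the hyperbola $\Re((\zeta+1)^2-4)=0$, the derivative of the left side is $0$ along $V_{-1}$. Along $V_1$ it is $-2x-2-8(x-1)/|\zeta-1|^2<0$. This proves the claim.

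Likewise $P_Q/(\zeta^2-9)$ is a convex combination of
\[
\frac{P_1}{\zeta^2-9}=\zeta-1+\frac4{\zeta+3}\qquad\text{and}\qquad\frac{P_{-1}}{\zeta^2-9}=\zeta+1+\frac4{\zeta-3}.
\]
The first has nonnegative real part on $\mathcal R$, and so does the second if $x\ge3$. If $1\le x\le3$, then $|\zeta-3|^2\ge2x^2-4x+6\ge4$. The real part of the second is then at least $x+1-(3-x)\ge0$. Taking reciprocals preserves the sign of the real part, so the comparison follows.

For \eqref{apriori}, use $\phi_{\pm1}=\frac12((\zeta\mp1)^2-4)$. The reflection $q\mapsto-q$ exchanges the two tips.
\end{proof}

\subsection{Rigidity of the symmetric fork}

For a constant control $Q\in(-1,1)$, write $\rho=\log(p_2/p_1)$ and $F(\rho)=\log(w_2/w_1)$.

\begin{lemma}\label{gain}
Define $\eta_*$ by $1/\eta_*=\sup_{\rho>0}F(\rho)/\rho$. Then $0.646<1/\eta_*\le0.664$.
\end{lemma}

\begin{proof}
The cubic $P_Q$ has one root $b$ in each of $(-3,-1)$, $(-1,1)$ and $(1,3)$. At a root, $Q=(b^3-5b)/(b^2+3)$. Put
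\[
\beta=\frac{9-b^2}{b^2+15},\qquad\ell=\log\Big|\frac{b-1}{b+1}\Big| .
\]
The residue of $1/V_Q$ at $b$ is $1-\beta$, so $\phi_Q=\frac12\prod(\zeta-b)^{1-\beta}$. Also
\[
|\phi_Q''(\pm1)|=4|\phi_Q(\pm1)/P_Q(\pm1)|,\qquad|P_Q(1)/P_Q(-1)|=e^\rho .
\]
Summing over the three roots therefore gives $F=\sum\beta\ell$ and $\rho=\sum\ell$. Differentiating $e^\rho=(b-1)^2(3+b)/((b+1)^2(3-b))$ gives $d\ell/d\rho=\beta$. We bound the three terms of
\[
F-\rho/2=\sum(\beta-\tfrac12)\ell .
\]

For the middle root, $\frac12<\beta\le\frac35$, and $\ell=0$ at $\rho=0$. Its term is at most $0.06\rho$.

The two outer terms cancel at $\rho=0$. For these roots put $v=8\cosh\ell-7=(b^2+15)/(b^2-1)>3$, so that $\beta=\frac12-\frac3{2v}$. Comparison of Taylor coefficients shows that $\ell\sinh\ell\le2(\cosh\ell-1)+\frac13(\cosh\ell-1)^2$. Hence
\[
\frac d{d\rho}\big[(\beta-\tfrac12)\ell\big]=\frac{3(v-3)(8\ell\sinh\ell-v)}{4v^3}\le\frac1{32}\Big(1+\frac{19}v-\frac{113}{v^2}+\frac{141}{v^3}\Big).
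\]
On $v\ge3$, the last bracket increases to a single maximum, less than $1.92$, near $v=9.57$. It equals $1.408$ at $v=5$. For $\rho>0$ the largest root exceeds $\sqrt5$ and so has $v<5$. Altogether
\[
F/\rho\le0.5+0.06+0.06+0.044=0.664 .
\]
The same formulas give $F'(0)=\frac{11}{25}+\frac{24}{25\sqrt5}\log\frac{1+\sqrt5}2\approx0.6466$.
\end{proof}

\begin{proposition}\label{rigid}
Let $\eta<\eta_*$. If a fork satisfies \eqref{law} on $(0,1]$ and $\sup|q|<1$, then $q\equiv0$ on $(0,1]$.
\end{proposition}

\begin{proof}
Let $Q=\sup|q|$, and let $\rho=\sup|\log(p_2/p_1)|$ be the corresponding value. Proposition \ref{compare} and reflection give $|\log(w_2/w_1)|\le F(\rho)$ at all times. By \eqref{law}, $\rho\le\eta F(\rho)\le(\eta/\eta_*)\rho$. So $\rho=0$.
\end{proof}

\subsection{The urn}

The urn with $u>0$ is a fork. Take $q=-1$ up to time $u^2/4$, which changes $\psi$ only by a constant. Then take $q=1$ for one unit of time, and afterwards $q=\pm1$ on unit intervals. The case $u<0$ is the mirror image.

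\begin{lemma}\label{urn}
There is $y_0>0$ such that, almost surely, either one tip of the urn is chosen only finitely often or $\liminf\min(\pi_1,\pi_2)\ge3y_0$. Moreover $0<\chi(u)\le A|u|^{2\eta}$, so $0<\Lambda(\eta)<\infty$.
\end{lemma}

\begin{proof}
Divide time into blocks with endpoints $t_k\approx(1+\vt_0/10)^kt_0$. Suppose that each tip receives at least $yt_k$ particles in the block ending at $t_k$. By Lemma \ref{tip}(a) and \eqref{apriori}, $A^{-1}\sqrt y\le w_j\le1$ throughout the next block. By Chernoff's bound, each tip then receives at least $A^{-1}y^{\eta/2}t_{k+1}$ particles in that block, except with probability $2\exp(-y^{\eta/2}t_k/A)$.

If the two particles before time $t_0$ went to different tips, we may start with $y=1/t_0$. Since $\eta<2$, the iteration $y\mapsto A^{-1}y^{\eta/2}$ increases to a positive fixed point. The total failure probability is at most
\[
\sum_k2\exp\big(-t_0^{1-\eta/2}(1+\vt_0/10)^k/A\big),
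\]
which tends to $0$ as $t_0\to\infty$. Applying this at the first change of tip after a large time proves the dichotomy. A late change of tip has positive probability, so $\chi(u)>0$.

While a tip receives no particles, the chain rule shows that its weight is proportional to $1/t$. So after $n$ particles at the new tip, the old tip has weight $u^2/(u^2+4n)$. If $|u|\le1$, the new tip has weight at least $2/\sqrt5$. Summing over $n$ gives $\chi(u)\le A|u|^{2\eta}$.
\end{proof}

We are free to decrease $y_0$, and will do so in Lemma \ref{good}.

\subsection{Uniqueness of path trees}

Forks describe any pair of tips shortly after their creation.

\begin{lemma}\label{blow}
Consider a sequence of chains in which a tip $x$ of weight $w$ is replaced by two tips at time $t_*$. Suppose that these obey \eqref{geo} apart from jumps, receive total capacity $r^2$ by time $t$, and stay at distance at least $g$ from the other tips, where $g\le1$. Suppose that $(t-t_*)/g^2\to0$, that the initial separation and the sum of the jump sizes are $o(r)$, and that
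\begin{equation}\label{needle}
S_{t_*}(x+r\zeta)/w\to\Im\zeta/|\zeta|\quad\text{locally uniformly in }\HH .
\end{equation}
Measure time by the capacity of the pair divided by $r^2$, and space from its midpoint in units of $r$. Then along a subsequence, $(p_2-p_1)/(p_1+p_2)$ converges weakly to a control $q$. The separation and $S/w$ converge to those of the fork with control $q$, locally uniformly on $(0,1]\times\HH$.
\end{lemma}

\begin{proof}
Near the pair, the other tips contribute to \eqref{geo} and \eqref{flow} a common translation, plus a field whose Lipschitz constant has time integral $O((t-t_*)/g^2)$. Remove the translation. Since $rk(r\zeta)\to2/\zeta$, the rescaled separation at rescaled time $a$ tends to $2\sqrt a$. The displacement of the midpoint by time $a$ is at most $\sqrt a+o(1)$. Along a subsequence where the controls converge weakly, the tips therefore converge uniformly to those of the fork. The backward flows and their derivatives then converge on compact subsets of $\HH$. The chain rule and \eqref{needle} finish the proof.
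\end{proof}

\begin{proposition}\label{unique}
Let $\eta<\eta_*$. At a branching of a path tree, the ratio of the rates of the two new tips tends to $1$. A path tree is determined by its initial angle, its branching times and the tips that branch.
\end{proposition}

\begin{proof}
With one tip there is nothing to prove. Suppose that two path trees with the same data agree up to $t_*>0$. We show that they agree slightly longer.

The function $h_j(z)=\log(|z|W_{t_*}(x_j+z))$ is harmonic. By Lemma \ref{tip}(b) with shrinking windows, it tends to $\log w_j(t_*)$ as $z\to0$. Hence \eqref{needle} holds, and $|\nabla h_j(z)|=o(1/|z|)$ in sectors. Let $Z$ be the backward trajectory from $x_j(t)$, relative to the tip, and let $Z_*$ be its value at time $t_*$. The chain rule gives
\begin{equation}\label{wformula}
\log w_j(t)=h_j(Z_*)+\Re\int_{t_*}^t\Big(p_j\Big[k'(Z)+\frac{k(Z)}Z\Big]+\sum_{i\ne j}p_i\Big[k'(Z+d_i)+\frac{k(Z+d_i)-k(d_i)}Z\Big]\Big)dr,
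\end{equation}
where $d_i=x_j-x_i$. All the brackets are analytic at $Z=0$. Below, $\Delta$ denotes the difference between the two solutions, and $\|\cdot\|$ is the supremum over a short interval after $t_*$. The terms $o(1)$ tend to zero with the length of this interval.

\emph{No branching at $t_*$.} The variable $Z^2$ satisfies a Lipschitz equation, namely \eqref{Omega} below. It stays near the negative axis, with $|Z|^2\asymp t-r$. Gronwall's inequality gives $\|\Delta x\|=o(1)\|\Delta p\|$ and $|\Delta Z|\le B|Z|\,\|\Delta p\|$. By \eqref{wformula}, $\|\Delta\log w\|=o(1)\|\Delta p\|$. Then \eqref{law} forces $\Delta p=0$.

\emph{Branching at $t_*$.} Label the new tips $1,2$, and use $a=(x_2-x_1)^2/4$ as time for both solutions. We have $\dot a=(p_1+p_2)(1+O(a))$. The unknowns are
\[
q=\frac{p_2-p_1}{p_1+p_2},\qquad\nu_i=\frac{p_i}{p_1+p_2}\quad(i\ge3).
\]
Apply Lemma \ref{blow} along any sequence $a\to0$. By Lemma \ref{tip}(a) with short windows, the weights divided by $w$ converge at every rescaled time. So the rescaled controls converge pointwise, and the limit fork satisfies \eqref{law} with $\sup|q|<1$. By Proposition \ref{rigid}, $q(a)\to0$ as $a\to0$.

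Now follow the backward trajectory from tip $2$ at time $a_0$. Use the variables $\zeta=1+Z/\sqrt a$ and $s=\log(a_0/a)$. Expanding $k$ gives
\begin{align*}
d\zeta/ds&=(1+O(a))V_q(\zeta)+O(a(1+|\zeta|)),\\
\log w_2&=h_2(Z_*)-\int_0^\infty\Big(\frac{1-q}2\Re\Big[\frac2{(\zeta+1)^2}+\frac1{\zeta+1}\Big]+O(a)\Big)ds .
\end{align*}
The error terms are smooth in $\zeta$, $q$, $\nu$, the midpoint and the other tips, and their derivatives obey the corresponding bounds. The positions of the tips change by at most $B\sqrt a$ times the change in $(q,\nu)$. Without $h_2$ and the error terms, these equations compute $G[q]$, the logarithm of $w_2$ in the fork with control $q$.

Interpolate linearly between the two controls $(q,\nu)$ and differentiate. Use the variable $(\zeta-1)^2$ for small $s$, and $e^{-s/2}\zeta$ afterwards. In these variables the variational equation has coefficients $O(e^{-s/2})$. As $a_0\to0$, they converge to those of the fork $q\equiv0$. The point $Z_*$ stays in a sector, and its relative variation is $O(\|\Delta q\|+\|\Delta\nu\|)$, so $h_2$ contributes only an error term. Consequently
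\[
|\Delta\log w_2|\le\big(\|DG(0)\|+o(1)\big)\|\Delta q\|+o(1)\|\Delta\nu\| ,
\]
and the same holds for $w_1$.

By \eqref{duhamel}, the derivative $DG(0)$ is integration against a nonnegative kernel. Its norm on $L^\infty$ is therefore attained at constants, and equals $F'(0)\le1/\eta_*$. For $i\ge3$, the first case shows that $|\Delta\log w_i|=o(1)(\|\Delta q\|+\|\Delta\nu\|)$. Equation \eqref{law} reads $q=\tanh(\frac\eta2\log(w_2/w_1))$ and $\nu_i=w_i^\eta/(w_1^\eta+w_2^\eta)$. Hence
\[
\|\Delta q\|\le(\eta/\eta_*+o(1))\|\Delta q\|+o(1)\|\Delta\nu\|,\qquad\|\Delta\nu\|\le B\|\Delta q\|+o(1)\|\Delta\nu\| .
\]
Both differences vanish. The two time changes then agree as well.
\end{proof}

\section{Ancestral trees and convergence for ALE}\label{conv}

\subsection{An auxiliary process}

Fix a small $\eps>0$ and a large integer $R$. The auxiliary process keeps a list of \emph{marked} tips, beginning with the tip of the first particle. Marked tips move with the forward flow. There are two kinds of step.

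A \emph{regular} particle is drawn from the ALE density, conditioned to lie within $\eps\delta$ of a marked tip. Its tip replaces that tip in the list.

A \emph{defect} occurs instead, independently of the past, with probability
\[
\frac{\lambda c}J\int_{\eps<|u|<1/\eps}|u|^{-\eta}\,du .
\]
We choose a marked tip $j$ with probability $\pi_j$, and $u$ with density proportional to this integrand. We attach the particle at $x_j+\delta u$ and mark both tips.

A defect starts a \emph{trial}, which lasts until this pair has received $R$ more particles. During a trial, the radius $\eps\delta$ for regular particles is replaced by $\sqrt{\sigma\delta}$. The trial has one of three outcomes.
\begin{itemize}
\item It \emph{heals} if all but the first $\log R$ of these particles go to one tip. The other tip is then unmarked.
\item Otherwise it \emph{splits} if the urn with the same $u$ and the same choices has $\min(\pi_1,\pi_2)\ge2y_0$ from particle $R/2$ to particle $R$.
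\item Otherwise the process is stopped. It is also stopped if a second defect occurs during the trial.
\end{itemize}

A \emph{line} is a sequence of successive marked tips, continued through either member of a pair. Let $N$ be the number of steps since the latest defect, or since the start if there has been none. We write $o_R(1)$ for quantities that tend to $0$ as $R\to\infty$ with $\eps$ fixed.

\begin{lemma}\label{good}
For each $\alpha>0$ there are $\kappa>0$ and a stopping time $n_*$ with
\[
\limsup_{c\to0}\PP(n_*\le T/c)\le A\eps^{2-\eta}+o_R(1)+\alpha,
\]
such that the following hold before step $n_*\wedge T/c$.
\begin{enumerate}
\item[(G1)] The offsets of the regular particles satisfy $\sum|u|\le\vt_0$. Defects are at least $\kappa/c$ steps from each other and from the start. Each trial heals or splits within $1/\kappa$ steps.
\item[(G2)] Marked tips are at least $\kappa$ apart, except that the latest pair is only at least $\kappa\delta\sqrt N$ apart.
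\item[(G3)] Outside trials, each marked tip satisfies Lemma \ref{tip}(c), has $w_j\ge\kappa\sqrt{nc}$, and receives the next particle with probability at least $\kappa$. If $N\ge1/\kappa$, it has received at least $\kappa\sqrt N$ of the last $\sqrt N$ particles.
\end{enumerate}
Moreover, given the past and $u$, the choices made in a trial converge in law to those of the urn.
\end{lemma}

\begin{proof}
We stop when one of the listed properties, or one of the counting estimates below, first fails. We argue by induction over the defects. Their times converge to a Poisson process, so their number is tight and they are well separated. The constant $\kappa$ decreases at each stage.

\emph{Offsets.} By Lemma \ref{tip}(c), the mass of the sampling interval at tip $j$ is
\begin{equation}\label{tipmass}
(1+o(1))\,J\sigma^{1-\eta}w_j^\eta .
\end{equation}
So tip $j$ is chosen with probability $(1+o(1))\pi_j$. The offset has conditional density at most $Ac|u|^{-\eta}$ on $[-\eps,\eps]$. Summing over regular particles gives
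\begin{equation}\label{moments}
\EE\sum|u|\le A\eps^{2-\eta},\qquad\EE\sum|u|^\eta\le A\eps .
\end{equation}
The first bound deals with the offsets in (G1).

Let $\omega_n$ be the sum, over marked tips, of $\sum_l|u_l|/\sqrt l$ taken over the regular particles of the line. By (G1) and (G3), a line waits a bounded expected time for its next particle. Hence
\begin{equation}\label{omega}
c\,\EE\sum_n\omega_n\le B\sqrt c .
\end{equation}
Defects are independent of the past, so we may also stop unless $\omega_n\le c^{1/4}$ at each defect.

\emph{Trials.} At a defect, Lemma \ref{tip}(b) with slowly shrinking windows gives \eqref{needle} for every $r\to0$. Take $r=\delta$. By \eqref{slit} and the chain rule, the weights of the pair after any fixed sequence of choices, divided by the weight $w$ of the parent, converge to those of the urn. A bounded number of particles at other tips has no effect in the limit. This proves the last assertion and shows that the length of a trial is tight. By Lemma \ref{urn}, all trials heal or split except with probability $o_R(1)$.

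\emph{Separated tips.} Suppose that there are $m$ marked tips, initially separated. Let $g_i$ be the least length of an arc containing $i+1$ consecutive tips, and put $g_m=2\pi$. Consider such an arc of length $d<g_{i+1}/2$. Growth at its own tips lengthens it. All other tips are at distance at least $g_{i+1}/2$, so $\dot d\ge-Ad/g_{i+1}^2$. The jumps total $O(\delta)$. By downward induction on $i$, all gaps stay bounded below until the next defect.

For a tip at distance at least $g$ from the others, the time interval can be covered by $A/g^2$ admissible windows. By Lemma \ref{tip}(a) and \eqref{koebe}, its weight falls by at most a bounded factor. For small $t$, Lemma \ref{tip}(a) with $t_0=0$ gives $w_1\asymp\sqrt t$.

\emph{A new pair.} It remains to control a pair that has split, during a short time $s_0$ independent of $c$. In that time it stays away from the other tips. Let $M\ge R/2$ be the number of particles it has received, and let $d$ be its separation. If $R$ is large, and then $s_0$ and $c$ are small, we claim that
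\[
2Mc\le d^2\le8Mc,\qquad\frac{wh}{2\sqrt{h^2+d^2}}\le S(x_j+ih)\le2w\quad\text{for }y_0\vt_0\le h/d\le1 .
\]
Otherwise a sequence of counterexamples would contradict Lemma \ref{blow} and \eqref{apriori}. Only $s_0$ and $c$, and not $R$, need depend on the previous value of $\kappa$.

Suppose that each tip has had conditional probability at least $y_0$ of receiving each of the pair's particles numbered $R/2$ to $M$. This is true for $M=R$. By Azuma's inequality, each tip has then received a fraction at least $y_0/2$ of the last $\vt_0M/10$ of them. The exceptional probabilities, summed over $M\ge R$, are $o_R(1)$. These last particles span an admissible window, so Lemma \ref{tip}(a) and the claim give
\[
A^{-1}\sqrt{y_0}\,w\le w_j\le Aw .
\]
The next conditional probability is thus at least $A^{-1}y_0^{\eta/2}$. Since $\eta<2$, this exceeds $y_0$ if $y_0$ was chosen small enough. The induction on $M$ closes.

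All weights are now bounded below, and by \eqref{koebe} so are all the $\pi_j$. Azuma's inequality gives the counts in (G3) and $M\ge\kappa N$. This gives (G2), and shows that the pair is separated after time $s_0$.
\end{proof}

\subsection{Comparison with ALE}

We must show that ALE does nothing that the auxiliary process forbids. Let $\mathcal Z_n$ be the total mass after $n$ particles, and let $\mathcal Z_n^0$ be the mass of the sampling intervals. Put
\[
b_n=\mathcal Z_n/\mathcal Z_n^0-1,\qquad\mu_n=\sigma^{1-\eta}((n\vee1)c)^{\eta/2}.
\]
Before $n_*$ we have $B^{-1}\mu_n\le\mathcal Z_n^0\le B\mu_n$. In addition to $n_*$, we stop at any defect for which $b_n>\sqrt c$. All sums over $n$ below end when the process stops.

Fix a large $L>1/\eps$. By (G1)--(G3) there is $N_1(L)$ with the following property. If $N\ge N_1(L)$, the last $\sqrt N$ steps form an admissible window with $\tau\ge2L^2c$ for every marked tip. In this window $\vt\to0$ as $N\to\infty$. Call such steps \emph{late} and the others \emph{early}. The number of early steps is bounded.

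Consider a sequence of clusters, as $c\to0$, each with a bounded list of tips at mutual distances at least $\eps\delta$. Call it \emph{concentrated} if $\mathcal Z_n\le B\mu_n$ and, for every $\alpha>0$, the angles farther than $\alpha\delta$ from the list have mass $o(\mu_n)$. The next two lemmas are proved in Section \ref{est}.

\begin{lemma}\label{onestep}
Always $\mathcal Z_{n+1}\le A(\mathcal Z_n+\mu_n)$. Concentration is preserved if a particle lands at distance at least $\eps\delta$ from the list and its tip is added to the list. It is also preserved if a particle lands at distance $o(\delta)$ from a listed tip and replaces it.
\end{lemma}

\begin{lemma}\label{far}
Let $\mathcal Z_n^{\rm far}$ be the mass of the angles farther than $L\delta$ from all marked tips. For large $L$,
\[
\EE\sum_{n\ \rm late}\mathcal Z_n^{\rm far}/\mu_n\le BL^{1-\eta}+o(1),
\]
where $B$ does not depend on $L$.
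\end{lemma}

\begin{proposition}\label{couple}
$\mathrm{ALE}(0,\eta)$ and the auxiliary process can be coupled so that they agree up to step $T/c$, with $n_*>T/c$, outside an event of arbitrarily small probability. The parameters are chosen in this order: $\eps$ small, $R$ large, $\kappa$ small, $c$ small.
\end{proposition}

\begin{proof}
Let $\mathcal D_n$ be the total variation distance between the two laws of the next angle, computed along the auxiliary process. Couple maximally at each step. For any $\alpha>0$, the processes separate before the auxiliary one stops with probability at most $\alpha+\PP(\sum\mathcal D_n>\alpha)$. So it suffices to make $\sum\mathcal D_n$ small in probability.

\emph{Late steps.} Write an angle near tip $j$ as $x_j+\delta u$, with $\eps<|u|\le L$. By Lemma \ref{tip}(b), \eqref{tipmass} and \eqref{scaling}, the mass divided by $\mathcal Z_n^0$ has density in $u$ equal to
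\[
\frac{\lambda c}J\,\pi_j|u|^{-\eta}\,\Pi(\delta u+i\sigma)^\eta\,e^{O(\vt+\omega+L^2c/\tau)+o(1)} .
\]
The first three factors are the defect density of the auxiliary process when $|u|<1/\eps$. Use bounded convergence where $\Pi\le4$ and Lemma \ref{stub} where $\Pi>4$. This gives
\[
\mathcal D_n\le c\,\xi_n+Ac\,\eps^{\eta-1}+A\sum_j\pi_j\sum_l|u_{j,l}|^\eta l^{-\eta}+B\,\mathcal Z_n^{\rm far}/\mu_n ,
\]
where $u_{j,l}$ are the offsets in the window of tip $j$. Here $\xi_n$ is bounded, and tends to $0$ when $N\to\infty$, $\omega_n\to0$ and $c\to0$.

By \eqref{omega}, the first terms have expected sum $o(1)$. In the third, $\pi_j$ is comparable to the probability that the next particle goes to tip $j$, and that particle increases each index $l$ by one. So the expected sum of these terms is at most $A\sum_ll^{-\eta}\,\EE\sum|u|^\eta\le A\eps$, by \eqref{moments}. With Lemma \ref{far},
\begin{equation}\label{late}
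\EE\sum_{n\ \rm late}\mathcal D_n\le A\eps^{\eta-1}+BL^{1-\eta}+o(1).
\end{equation}
The same estimates give $\EE\sum_{n\ \rm late}b_n\le B$. Defects occur at late steps, each with probability $O(c)$. So a defect with $b_n>\sqrt c$ has probability $O(\sqrt c)$.

\emph{Early steps.} The disk is concentrated, since $\mu_0\to\infty$. So is the cluster just before a defect, since $b_n\le\sqrt c$. Any bounded number of regular offsets are $o(1)$ in probability. By Lemma \ref{onestep}, the cluster is concentrated at all early steps, provided we keep in the list a tip that has just been unmarked. By Lemma \ref{tip}(c), $\mathcal D_n$ is then $o(1)$ in probability, apart from the relative mass of that tip.

In the urn, after $M\ge R$ particles, its weight is at most $A(\log R+\eps^{-2})/M$ times the weight of the surviving tip. Its expected total contribution is therefore at most
\[
A\sum_{M\ge R}\big((\log R+\eps^{-2})/M\big)^\eta+o(1)=o_R(1)+o(1)
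\]
per defect. Choosing $L$ large after $\kappa$ in \eqref{late} completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

Consider the auxiliary process on the event $n_*>T/c$. Let $p_j(t)$ be the indicator that tip $j$ is growing. By (G1) and (G2), the tips are uniformly H\"older continuous, up to jumps of total size $O(\delta)$. Pass to a subsequence and use Skorokhod's representation. We may then assume that the defect times and outcomes converge, that the tips converge uniformly, and that the $p_j$ converge weakly. By \eqref{flow}, the maps converge.

\emph{The equations.} Equation \eqref{geo} passes to the limit. A healed trial leaves no trace. By (G2) and (G3), a split produces two tips that are distinct at all later times, and all the limiting $p_j$ are bounded below.

Fix $t$ away from the defect times. Apply Lemma \ref{tip}(a), on the same short window, to the discrete chain and to its limit. The function $S_{t_0}$ is evaluated there at an interior point, where it converges. Shrinking the window shows that the weights converge whenever $\omega_n\to0$. By \eqref{omega}, this gives convergence in measure in $t$. It also gives convergence just before each defect. Over any interval between defects, the number of particles at tip $j$ differs from $\sum_n\pi_j$ by a martingale with bounded increments plus $o(1/c)$. Hence \eqref{law} holds, and the limit is a path tree.

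\emph{The clusters.} Take an admissible window $[t_0,t]$ with $\tau$ small and independent of $c$. By Lemma \ref{tip}(b) and Koebe's theorem, $U_t$ maps the half-disk of radius $\sqrt\tau$ about $x_j(t)$ to within $A\tau/w_j(t)$ of the point $U_{t_0}(x_j(t_0)+2i\sqrt\tau)$. This image contains everything grown from tip $j$ or its descendants during a further time $\tau/B$. So the arcs are equicontinuous, and they are approximated by values of the maps at interior points. They converge uniformly, which gives Hausdorff convergence.

In a path tree, a point joins the cluster at time $t$ exactly when its forward trajectory reaches some $x_j(t)$. By \eqref{Omega} below, exactly one trajectory in $\HH$ does so for each pair $(j,t)$. Distinct pairs give distinct points. The arcs are thus simple and meet only at the forks.

\emph{The branching times.} Given the past and $u$, a trial splits with probability $\chi_R(u)+o(1)$, where $\chi_R(u)$ is the corresponding probability for the urn. So, unless the process is stopped, the limiting branching times are those of a Poisson process of rate
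\[
\frac\lambda J\int_{\eps<|u|<1/\eps}\chi_R(u)|u|^{-\eta}\,du .
\]
By Lemma \ref{urn}, $\chi_R\to\chi$. The rate therefore tends to $\lambda\Lambda(\eta)$ as $R\to\infty$ and then $\eps\to0$. Total variation distance is lower semicontinuous under weak convergence, so Proposition \ref{couple} transfers these conclusions to ALE. This proves Theorem \ref{main1}.

\emph{The limit law.} Let $\eta<\eta_*$. Generate the choice of tip and the outcome at each defect from independent uniform variables. The weights converge just before each defect, so in the limit tip $j$ is chosen with conditional probability $p_j$. By Proposition \ref{unique} and induction over the defects, the limit is the path tree determined by these variables. It exists up to time $T$ outside an event of arbitrarily small probability. Letting $R\to\infty$ and $\eps\to0$ proves both existence and convergence in Theorem \ref{main2}(ii).

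\emph{The angles.} Formula \eqref{wformula} holds equally for the complex logarithm of $U_t'(x_j+z)/z$. Hence $U_t(x_j+z)-U_t(x_j)\sim C_jz^2$ as $z\to0$, with $C_j\ne0$ continuous in $t$ up to the branching time. The parent arc has direction $-C_j$. By Proposition \ref{unique} and Lemmas \ref{blow} and \ref{tip}(b), the new arcs have directions $C_j\phi_0(\pm1)$. Since $\phi_0=\frac12\zeta^{2/5}(\zeta^2-5)^{4/5}$, the arguments of $\phi_0(\pm1)$ are $\pi\mp\pi/5$. This completes the proof of Theorem \ref{main2}. \qed

\section{Estimates on conformal maps via Loewner's equation}\label{est}

\subsection{Near a tip}

\begin{proof}[Proof of Lemma \ref{tip}]
Let a dot denote the derivative along the backward flow, and let $U'$ be the spatial derivative of that flow. Put $\gamma=p_j+\sum_{i\ne j}p_i|x_i-x_j|^{-2}$, so that $\int\gamma\le\vt$. While $|Z|\le g/2$, equations \eqref{geo} and \eqref{flow} give
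\begin{equation}\label{Omega}
(Z^2)^{\textstyle\cdot}=-4p_j+O(\gamma)Z^2,\qquad(\log(U'Z))^{\textstyle\cdot}=O(\gamma).
\end{equation}
Both $O(\gamma)$ terms are analytic in $Z$. At the $l$th jump, $Z_l$ becomes $Z_l+\delta u_l$. Gronwall's inequality and induction on $l$ give
\begin{equation}\label{Zl}
Z_l^2=z^2-4lc+O\big((\vt+\omega)(|z|^2+lc)\big).
\end{equation}
In the same way, the final value $Z_*$ satisfies $Z_*^2=z^2-4\tau+O((\vt+\omega)\tau)$ when $|z|^2\le\tau$. In particular $|Z|\le g/2$ throughout, and $Z_*$ is located as claimed.

The second equation in \eqref{Omega} gives $|U'Z_*|=|z|\,\Pi^{-1}e^{O(\vt)}$. Therefore
\[
W_t(x_j+z)=\frac{\Pi(z)}{|z|}\,\frac{|Z_*|}{\Im Z_*}\,S_{t_0}(x_j(t_0)+Z_*)\,e^{O(\vt)} .
\]
Suppose that $|z^2-4lc|\ge\alpha(|z|^2+lc)$ for all $l$. Then \eqref{Zl} gives $\Pi=1+O(\omega)$ once $\vt+\omega$ is small in terms of $\alpha$. This condition holds as $z\to0$, in sectors, and at $z=\delta u+i\sigma$ when $u^2/4$ is not an integer. Parts (a) and (b) follow because $\log S_{t_0}$ is hyperbolically Lipschitz. If $\tau=0$, the flow is analytic at the tip with derivative $e^{O(\vt)}$, which gives (a).

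For (c), run the flow back only to the start of the tip's latest step. By \eqref{slit}, the map $z\mapsto Z_1$ extends analytically to $|z|<\delta$. It takes values at bounded hyperbolic distance from $2i\delta$, and $|Z_1'(z)/z|\asymp1/\delta$. So $\log(|z|W_t(x_j+z))$ extends to a harmonic function of bounded oscillation on this disk, and the gradient estimate gives (c). A further particle at distance at least $\eps\delta$ composes the map with a conformal map of bounded distortion on a smaller disk.
\end{proof}

\begin{proof}[Proof of Lemma \ref{stub}]
By \eqref{Omega}, at most one index $l$ has $|Z_l|\le\delta/2$. The other factors of $\Pi$ have product at most $2$. So if $\Pi>4$, such an index exists and
\[
\Pi\le4\delta|u_l|/|Z_l+\delta u_l| .
\]
By \eqref{Zl}, $|z|\asymp\delta\sqrt l$.

Run the flow forward from $Z_l$, and also from the real point $\pm\delta|u_l|$ on the same side of the tip. The second trajectory ends at a real point $b_l^\pm$ that does not depend on $z$, with $|b_l^\pm|\asymp\delta\sqrt l$. After one step both trajectories are near $\pm2\delta$. They then stay on that side, at distance at least $\delta$ from the tip. By \eqref{Omega}, the difference of their squares grows by at most a bounded factor, each later jump contributing $1+O(|u|)$. Hence
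\[
|z^2-(b_l^\pm)^2|\le A|Z_l^2-\delta^2u_l^2|\le A\delta|Z_l+\delta u_l| .
\]
It follows that $\Pi/|z|\le A|u_l|/(l\,|z-b_l^\pm|)$. Integrate the $\eta$th power and sum over $l$ and the sign.
\end{proof}

\subsection{Away from the tips}

\begin{proof}[Proof of Lemma \ref{onestep}]
Let $f$ be the map of the new particle, attached at $\theta$, and write $W=W_{nc}$. The new density is $W(f)^\eta|f'|^{-\eta}$. The map $f$ sends $\{y>\sigma\}$ into itself. If $H$ is a bounded periodic harmonic function there, then $H\circ f$ and $H$ have the same mean on $y=\sigma$, since both means equal the value at infinity. By subharmonicity,
\begin{equation}\label{sub}
\int W(f(x+i\sigma))^\eta\,dx\le\mathcal Z_n .
\end{equation}
For $|x-\theta|\ge\delta$ we have $|f'|\ge1/A$. For $|x-\theta|<\delta$, \eqref{slit} and \eqref{koebe} bound the mass by $A\mu_n$. This proves the first claim.

For concentration, consider angles $x$ farther than $\alpha\delta$ from the new list, so that $|f'|\ge\alpha/A$. Let $E$ be the union of the disks of radius $\alpha'\delta$ about the old listed tips, where $\alpha'$ is much smaller than $\alpha$ and $\eps$. Put $h=\delta/\log(1/c)$. There are three cases for $z=f(x+i\sigma)$.

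If $z\in E$, then $z$ lies in the disk about the replaced tip. There $|f'|\ge1/(A\alpha')$, and by \eqref{sub} the mass is at most $B(\alpha')^\eta\mu_n$.

If $\Im z>h$, then $|x-\theta|\le3\delta$. By \eqref{koebe}, the mass is at most $B\delta h^{-\eta}\sigma^{\eta-1}\mu_n=o(\mu_n)$.

Otherwise, bound $W(z)^\eta$ by the Poisson integral of its values on $y=\sigma$. The angles farther than $\alpha'\delta/2$ from the old list give a harmonic function of mean $o(\mu_n)$. The remaining angles give at most $B\mu_nh/\operatorname{dist}(z,\text{list})^2$. Since $f$ moves points by $O(\delta)$, the integral of this over $x$ is $o(\mu_n)$ for fixed $\alpha'$.

Let $c\to0$ and then $\alpha'\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{far}]
By Koebe's theorem, $\mathcal Z_n^{\rm far}$ is comparable to $\sigma^{-1}\int W_{nc}^\eta$, where the integral is with respect to area, over the points $z$ with $\sigma<\Im z<2\sigma$ above the angles in question. Follow the backward orbit $z_k=U_{kc,nc}(z)$. Let $k$ be the largest index such that
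\[
|z_k-\theta_k|\le10\delta\qquad\text{or}\qquad\Im z_k>c^{3/4},
\]
and let $k=0$ if there is none. By \eqref{slit}, between times $kc$ and $nc$ the orbit has height at most $2c^{3/4}$ and stays at least $9\delta$ from the driving point. The field in \eqref{flow} has derivative with negative real part within distance $\delta$ of this orbit. So the forward flow is defined and univalent on the whole disk of radius $\delta$ about $z_k$. Let $v=\Re z_k$, and let $D\le1$ be the derivative of the forward flow at $v$. Koebe's theorem gives
\begin{equation}\label{expand}
|U_{kc,nc}'(z)|\asymp\Im z_k/\sigma\asymp1/D .
\end{equation}

\emph{Orbits that meet no particle.} If $k=0$, then $W_{nc}(z)\le A$. If $\Im z_k>c^{3/4}$, then $W_{nc}(z)\le A\sigma c^{-3/2}\le A$, by \eqref{koebe} and \eqref{expand}. Since $\eta<2$, these points contribute at most $A\sum_n1/\mu_n\le A\sigma^{\eta-1}/c=o(1)$.

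\emph{Screening.} Now suppose that $|z_k-\theta_k|\le10\delta$. Follow the line of the marked tip nearest to $v$. At a split, continue with the tip nearer to the orbit of $v$. At a healed trial, continue with the survivor. Let $l$ be the number of particles this line receives in steps $k+1,\dots,n$.

Consider the arc between the orbit of $v$ and this tip. Each of the $l$ particles increases its squared length by at most $4c$, because $\cot(x/2)\le2/x$. Growth outside the arc shortens it. Offsets and trials add at most $B\delta$ in total. So its length is at most $2\delta\sqrt l+B\delta$.

This has two consequences. First, $l\ge L^2/16$ for large $L$. Second, the derivative of $\cot(x/2)$ is at most $-2/x^2$, so
\[
D\le\exp\Big(-\sum_{i\le l}\frac2{(2\sqrt i+B)^2}\Big)\le Bl^{-1/2}.
\]
Change variables from $z$ to $z_k=v+iY$ and use \eqref{expand}. The points with a given $k$ and a given line have mass at most
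\begin{equation}\label{class}
\frac A\sigma\int_{Y\ge\sigma\sqrt l/B}\Big(\frac\sigma Y\Big)^{\eta+2}M_k\,dY\le B\,l^{-(\eta+1)/2}M_k,\qquad M_k=\sup_{\sigma\le Y\le\delta}\int W_{kc}(v+iY)^\eta\,dv,
\end{equation}
where the last integral is over the possible values of $v$.

\emph{Bounds on $M_k$.} Call $k$ \emph{exceptional} if $N<N_1(10)$ at step $k$, or if particle $k$ is the last in its line before a defect. The number of exceptional $k$ is bounded independently of $L$, and each has $M_k\le B\mu_k$. In the first case this follows from the first claim of Lemma \ref{onestep}, since $b_n\le\sqrt c$ at defects. In the second it follows from Lemmas \ref{tip}(b) and \ref{stub}.

For any other $k$ we have $\delta\le|v-\theta_k|\le10\delta$. Indeed, a closer point would stay within $\delta$ of the marked tip until the next particle of the line arrived, contradicting the maximality of $k$. Lemmas \ref{tip}(b) and \ref{stub} then give
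\[
M_k\le A\mu_k\Big(c+\sum_i|u_i|^\eta i^{-\eta}\Big),
\]
where the $u_i$ are the offsets in the window ending at step $k$. This bound is determined at step $k$. By (G1), the sum of the brackets over $k$ is at most $B$.

\emph{Summation.} There are boundedly many lines, and each waits a bounded expected time for its next particle. Hence, given the past at step $k$,
\[
\EE\sum_n\sum_{\rm lines}l^{-(\eta+1)/2}\,\mathbf 1_{\{l\ge L^2/16\}}\le BL^{1-\eta}.
\]
For the last particle before a defect, condition at the defect instead. Since $\mu_k\le\mu_n$, summing \eqref{class} over $k$ and $n$ proves the lemma.
\end{proof}

\end{document}
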